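\documentclass[reqno]{amsart}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\DO{\Delta_\Omega}
\newcommand\eps{\varepsilon}
\newcommand\Loc{{\mathrm{loc}}}

\begin{document}

\title[Arbitrary initial values]{The nonlinear heat equation with arbitrary initial values in supercritical Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $u_t=\Delta u+|u|^\alpha u$, on $\R^N$ or on a smooth bounded domain with the Dirichlet condition, in the Lebesgue spaces where it is ill posed. If $(N-2)\alpha<4$ and $1<q<\frac{N\alpha}2$, we show that \emph{every} $u_0\in L^q$ is the initial value of a continuum of global solutions, continuous into $L^q$ and classical for $t>0$. For all $\alpha\ge\frac2N$, every $u_0\in L^1$ has infinitely many solutions on any given bounded time interval. In contrast, if $(N-2)\alpha>4$ and $\alpha+2\le q<\frac{N\alpha}2$, then some $u_0\in L^q$ have no local solution of this type, even a sign-changing one. We also prove nonuniqueness for bounded perturbations of $\mu|x-x_0|^{-2/\alpha}$, as conjectured by Cazenave, Dickstein, Naumkin and Weissler.
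\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{NLH}
u_t=\Delta u+|u|^\alpha u,\qquad u_{|\partial\Omega}=0,\qquad u(0)=u_0,
\end{equation}
where $\alpha>0$ and $\Omega$ is either $\R^N$ or a smooth bounded domain of $\R^N$. The problem is locally well posed in $L^q(\Omega)$, $q\ge1$, if $q>\frac{N\alpha}2$ or $q=\frac{N\alpha}2>1$, see~\cite{W,BC,QS}. In the remaining cases, some nonnegative initial values have no nonnegative local solution~\cite{W,BC,LRSV}, and uniqueness may fail~\cite{HW}.

Cazenave, Dickstein, Naumkin and Weissler~\cite{CDNW1,CDNW2} discovered that such initial values may still have sign-changing solutions. The main theorems of~\cite{CDNW2} provide infinitely many local solutions when $\alpha<\frac4{N-2}$ and $u_0$ equals $\mu|x-x_0|^{-2/\alpha}$ near a point $x_0$ and is bounded elsewhere. Three questions are left open there. Is there an initial value with no local solution at all? Does nonuniqueness hold in $L^q(\R^N)$? Is it enough that $u_0-\mu|\cdot-x_0|^{-2/\alpha}$ be bounded? We address all three. Our main conclusion is that, in the Sobolev subcritical case, no assumption on $u_0\in L^q(\Omega)$ is needed.

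We fix some terminology. The heat semigroup on $\Omega$ is $e^{t\DO}$, its kernel is $G_\Omega$, and $G(t,x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$. A \emph{regular solution} on an interval $I\subset(0,\infty)$ is a classical solution of the equation and of the boundary condition which is bounded on $I'\times\Omega$ for every compact $I'\subset I$. A \emph{bounded solution} on $[0,T]$ is a solution in $L^\infty((0,T)\times\Omega)$ of
\begin{equation}\label{INT}
u(t)=e^{t\DO}u_0+\int_0^te^{(t-s)\DO}|u(s)|^\alpha u(s)\,ds
\end{equation}
with $u_0\in L^\infty(\Omega)$. The condition $\alpha<\frac4{N-2}$ is void if $N\le2$.

\begin{thm}\label{thA}
Let $\frac2N<\alpha<\frac4{N-2}$ and $1<q<\frac{N\alpha}2$. For every $u_0\in L^q(\Omega)$ there is a family $(u^m)_{|m|<m_0}$, $m_0>0$, of distinct regular solutions on $(0,\infty)$ which satisfy $u^m(0)=u_0$, equation~\eqref{INT}, and
\[
u^m\in C([0,\infty),L^q(\Omega))\cap C((0,\infty),C_0(\Omega))\cap L^{q+\alpha}((0,\infty)\times\Omega).
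\]
Moreover, $\|u^m(t)\|_\infty\le Ct^{-1/\alpha}$ and $\|u^0(t)\|_q\le C\|u_0\|_q$ for all $t>0$, with $C$ independent of $u_0$ and $m$.
\end{thm}

For $q=1$ there is no upper restriction on $\alpha$, and the endpoint $\alpha=\frac2N$ is allowed. In addition, the solution can be made to follow any bounded solution.

\begin{thm}\label{thB}
Let $\alpha\ge\frac2N$, let $v$ be a bounded solution on $[0,T]$, and suppose $u_0-v(0)\in L^1(\Omega)$. For every $\eps\in(0,T)$ there is a regular solution $u$ on $(0,T]$ which satisfies $u(0)=u_0$, equation~\eqref{INT}, and
\begin{gather*}
u-v\in C([0,T],L^1(\Omega)),\qquad |u|^\alpha u-|v|^\alpha v\in L^1((0,T)\times\Omega),\\
\|u(t)-v(t)\|_\infty\le\eps\quad\text{for }\eps\le t\le T.
\end{gather*}
In particular, every $u_0\in L^1(\Omega)+L^\infty(\Omega)$ has infinitely many local solutions, and every $u_0\in L^1(\Omega)$ has infinitely many solutions in $C([0,T],L^1(\Omega))$ for each $T>0$.
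\end{thm}

Theorem~\ref{thA} is false above the Sobolev exponent, even locally in time.

\begin{thm}\label{thC}
Let $N\ge3$, $\alpha>\frac4{N-2}$ and $\alpha+2\le q<\frac{N\alpha}2$. There exists $\mu_1=\mu_1(N,\alpha)$ with the following property. If $u_0\in H^1_0(\Omega)\cap L^q(\Omega)$ equals $\mu|x-x_0|^{-2/\alpha}$ near some $x_0\in\Omega$, with $|\mu|\ge\mu_1$, then for no $T>0$ is there a regular solution $u$ on $(0,T)$ such that $u(t)\to u_0$ in $L^q(\Omega)$ as $t\downarrow0$.
\end{thm}

These initial values are dense in $L^q(\Omega)$. Our last result is the extension conjectured in~\cite{CDNW2}. It includes the case $\alpha\le\frac2N$, where the singularity is not integrable.

\begin{thm}\label{thD}
Let $0<\alpha<\frac4{N-2}$, $\mu\in\R$, $x_0\in\Omega$, and suppose $u_0-\mu|\cdot-x_0|^{-2/\alpha}\in L^\infty(\Omega)$. There is a sequence of distinct, sign-changing regular solutions $u^m$ on intervals $(0,T^m)$ such that $u^m(t)\to u_0$ in $L^p_\Loc(\overline\Omega\setminus\{x_0\})$ as $t\downarrow0$, for all $p<\infty$. They belong to $C((0,T^m),C_0(\Omega))$ if $\Omega$ is bounded or if $u_0$ tends to $0$ at infinity, and they satisfy~\eqref{INT} if $\alpha>\frac2N$.
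\end{thm}

The idea behind Theorems~\ref{thA} and~\ref{thB} is to use nonuniqueness as a control. A solution with initial value $0$, such as the one of Haraux and Weissler~\cite{HW}, creates mass without changing $u_0$. We show that to a given solution one can add a perturbation of this kind, issued from a chosen point and creating a prescribed mass. The key estimate comes from Quittner's Liouville theorem~\cite{Q}. Going from small scales to large ones, we add such perturbations wherever the solution is about to exceed a small multiple of $t^{-1/\alpha}$. Each addition lowers a functional equivalent to $\|u\|_q^q$, and this bounds their number. For $q=1$, it suffices that the nonlinearity multiplies the mass of a narrow bump by a fixed factor larger than $1$. This gain is then iterated in the manner of convex integration (compare~\cite{DLS}).

These results do not cover every case. They decide whether all $u_0\in L^q(\Omega)$ have a regular solution continuous into $L^q(\Omega)$, except when $\alpha\ge\frac4{N-2}$ and $1<q<\alpha+2$. We do not know the answer in that range.

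Several other works are close to this one. Glogi\'c, Hofmanov\'a, Lange and Luongo~\cite{GHLL} construct two solutions in $L^q(\R^N)$, $1\le q<\frac{N\alpha}2$, for particular radial initial values, when $N\ge3$ and $\alpha+1$ is below the Joseph--Lundgren exponent. For $\alpha=\frac2N$, Torebek~\cite{T1} constructs a positive solution with initial value $0$. By placing copies of it at finitely many points, he proves nonuniqueness in $L^1$ for every \emph{bounded} initial value on a bounded domain. Matos and Terraneo~\cite{MT} prove nonuniqueness for all initial values when $q=\alpha+1=\frac N{N-2}$, with solutions that are singular for $t>0$. For large data in the supercritical case, Blatt and Struwe~\cite{BS} prove instantaneous blowup of the minimal nonnegative solution.

Brezis and Cazenave~\cite[Section~7.5]{BC} asked whether, for $\alpha=\frac2N$, some $u_0\in L^1(\Omega)$ has no regular solution continuous into $L^1(\Omega)$. The theorem of Celik and Zhou~\cite{CZ} is commonly quoted as giving such a $u_0$. By Theorem~\ref{thB} there is none if solutions may change sign, so that this nonexistence statement has to be read as one about nonnegative solutions. The question for sign-changing solutions is singled out in~\cite{T2}.

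Theorem~\ref{thC} is proved in Section~\ref{sNE}. The perturbations issued from a point are constructed in Section~\ref{sSeed} and used in Section~\ref{sLq} to prove Theorem~\ref{thA}. Sections~\ref{sL1} and~\ref{sSS} contain the proofs of Theorems~\ref{thB} and~\ref{thD}. Linear estimates and a universal bound are collected in two appendices. Throughout, $f(u)=|u|^\alpha u$ and $\beta=\frac1\alpha$.

\section{Nonexistence in the supercritical case}\label{sNE}

We use a weighted form of the classical negative energy criterion (see~\cite{Ball,QS}). Let $\rho(x)=e^{-|x|}$, so that $|\nabla\rho|\le\rho$, and set
\[
H(w)=\frac12\int_\Omega\rho w^2,\quad D(w)=\int_\Omega\rho|\nabla w|^2,\quad P(w)=\int_\Omega\rho|w|^{\alpha+2},\quad E=\frac D2-\frac P{\alpha+2}.
\]

\begin{lem}\label{lBU}
There exist $t_*,H_*>0$, depending only on $N$ and $\alpha$, such that no regular solution on an open interval containing $[s,s+t_*]$ satisfies both $E(u(s))\le0$ and $H(u(s))\ge H_*$.
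\end{lem}

\begin{proof}
Since $u$, $\nabla u$ and $u_t$ are bounded on $[s,s+t_*]\times\Omega$, we may compute, with $\nu=2+\frac\alpha2$,
\begin{gather*}
E'=-\int\rho u_t^2-\int u_t\nabla\rho\cdot\nabla u\le\frac D4,\\
H'=P-D-\int u\nabla u\cdot\nabla\rho\ge-\nu E+\frac\alpha8D+\frac{\alpha}{2(\alpha+2)}P-\frac4\alpha H.
\end{gather*}
Let $t_*=\frac\alpha{2\nu}$. If $E(u(s))\le0$, the first line gives $\nu\int_s^tE\le\frac\alpha8\int_s^tD$ for $s\le t\le s+t_*$. By H\"older's inequality, the second line then yields
\[
H(u(t))\ge H(u(s))+\int_s^t\Bigl(cH^{1+\frac\alpha2}-\frac4\alpha H\Bigr)
\]
with $c=c(N,\alpha)>0$. If $H_*$ is large, this forces $H$ to blow up before $s+t_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
Since $2+\frac4\alpha<N$, the quantities $H,D,P$ are finite for the function $\mu|x|^{-2/\alpha}$ on $\R^N$. We choose $\mu_1$ so that this function has $E<0$ and $H>H_*$ whenever $|\mu|\ge\mu_1$.

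Suppose that $u$ exists, and let $x_0=0$. Consider the solution $\lambda^{2/\alpha}u(\lambda^2t,\lambda x)$ on $\lambda^{-1}\Omega$. As $\lambda\to0$, the values of $H,D,P$ at its initial value converge to those at $\mu|x|^{-2/\alpha}$, by the exponential decay of $\rho$. After rescaling, we may therefore assume that $T>t_*$, $E(u_0)<0$ and $H(u_0)>H_*$.

Let $w=u-u_0$. Since $q\ge\alpha+2$, we have $w(t)\to0$ in $L^{\alpha+2}(\rho\,dx)$ and in $L^2(\rho\,dx)$. Hence, as $t\downarrow0$,
\begin{align*}
\frac d{dt}H(w)&=-D(u)+\int\rho\nabla u\cdot\nabla u_0-\int w\nabla u\cdot\nabla\rho+\int\rho f(u)w\\
&\le-D(u)+D(u)^{\frac12}\bigl(D(u_0)^{\frac12}+o(1)\bigr)+o(1).
\end{align*}
The function $H(w(t))$ is nonnegative and tends to $0$, so its derivative is nonnegative along some sequence $s_n\downarrow0$. Thus $\limsup D(u(s_n))\le D(u_0)$. For large $n$ we obtain $E(u(s_n))<0$, $H(u(s_n))>H_*$ and $s_n+t_*<T$, which contradicts Lemma~\ref{lBU}.
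\end{proof}

\section{Perturbations issued from a point}\label{sSeed}

In this section and the next, $\frac2N<\alpha<\frac4{N-2}$ and $\gamma=\frac N2-\beta>0$. We perturb a given solution $U$ by a function $w$ with initial value $0$. The constant $A_0$ is the same in the hypothesis~\eqref{Ha} and in the conclusion~\eqref{S1}, which will allow us to repeat the operation any number of times.

\begin{prop}\label{pSeed}
There exist $A_0,A_1,R\ge1$, depending only on $N$ and $\alpha$, with the following property. Let $m\ne0$, $\tau=R|m|^{1/\gamma}$, $\tau\le T<\infty$, and suppose $\{|x-x_0|\le R\sqrt\tau\}\subset\Omega$. Let $U$ be a regular solution on $(0,T]$ such that
\begin{align}
|U|&\le(A_0+1)t^{-\beta}&&\text{on }(0,T]\times\Omega,\label{Ha}\\
|U|&\le t^{-\beta}&&\text{for }t\le\tau,\ |x-x_0|\le R\sqrt t.\label{Hb}
\end{align}
Then there is a function $w$, of the sign of $m$, such that $U+w$ is a regular solution on $(0,T]$,
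\begin{gather}
|w|\le A_0t^{-\beta},\label{S1}\\
|w|\le A_1\min\{t^{-\beta},|m|t^{-\frac N2}\}e^{-\frac{|x-x_0|^2}{8t}},\label{S2}
\end{gather}
and $F=f(U+w)-f(U)$ satisfies
\begin{equation}\label{S3}
\int_0^T\!\!\int_\Omega F=m,\qquad w(t)=\int_0^te^{(t-s)\DO}F(s)\,ds.
\end{equation}
The same holds on $(0,\infty)$, with $T=\infty$, provided $\int_1^\infty\|U(t)\|_\infty^\alpha dt<\infty$.
\end{prop}

We call $w$ a \emph{seed} with center $x_0$ and mass $m$.

\begin{proof}
We may assume $m>0$ and $x_0=0$. The constant $A_0$ is specified in Step~2, independently of $A_1$ and $R$. Fix $\phi\in C^\infty_{\mathrm c}(B_1)$ with $0\le\phi\le1$ and $\phi\not\equiv0$. Let $T<\infty$ and $0<s<\tau/4$. For $a\ge0$, let $U+w_a$ be the solution, for $t\ge s$, such that $w_a(s)=as^{-\beta}\phi(\cdot/\sqrt s)$. Both $w_a$ and $F_a=f(U+w_a)-f(U)$ are nonnegative. We say that $a$ is admissible if $w_a$ exists on $[s,T]$, $w_a\le2A_0t^{-\beta}$, and
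\[
M(a):=\int_\Omega w_a(s)+\int_s^T\!\!\int_\Omega F_a\le m.
\]
In Steps 1 and 2, $a$ is admissible and $w=w_a$.

\emph{Step 1: proof of~\eqref{S2}.} We have $w_t-\Delta w=Vw$ with $0\le V\le L/t$, where $L=(\alpha+1)(3A_0+1)^\alpha$. Moreover, $\|w(t)\|_1\le m$, and $\|w(s)\|_\infty\le Cms^{-N/2}$. We apply~\eqref{LIN} on $[t/2,t]$ if $t\ge2s$, and on $[s,t]$ otherwise, and obtain $w\le Cmt^{-N/2}$. For $\kappa\in\{\beta,\frac N2\}$, the function $\psi=t^{-\kappa}e^{-|x|^2/8t}$ satisfies
\[
\psi_t-\Delta\psi=\Bigl(\frac{|x|^2}{16t}+\frac N4-\kappa\Bigr)\frac\psi t\ge\frac Lt\psi\qquad\text{if }|x|^2\ge16(L+N)t.
\]
Since $w(s)$ vanishes in this region, comparison there gives~\eqref{S2}, with $A_1$ depending only on $N,\alpha,A_0$. We fix $R\ge1$ such that $R\ge2A_1^{1/\gamma}$ and $A_1e^{-R^2/32}\le1$. Then
\begin{equation}\label{core}
w\le t^{-\beta}\quad\text{outside}\quad\mathcal C=\{t\le\tau/2,\ |x|\le R\sqrt t/2\}.
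\end{equation}

\emph{Step 2: proof of~\eqref{S1}.} Let $0<c\le1$ and $(t,x)\in\mathcal C$ with $t\ge(1+c)s$. For $r^2=ct/16$, the cylinder $\{|t'-t|<r^2,\ |x'-x|<r\}$ is contained in $\{s\le t'\le\tau,\ |x'|\le R\sqrt{t'}\}$. By~\eqref{Hb}, $U+w\ge-r^{-2\beta}$ there, so that Lemma~\ref{lUB} gives
\begin{equation}\label{inner}
w(t,x)\le\bigl(C_*(16/c)^\beta+1\bigr)t^{-\beta}.
\end{equation}
On the other hand, $w(2s,0)\ge as^{-\beta}[e^{\Delta_{B_1}}\phi](0)$. Taking $c=1$ in~\eqref{inner}, we see that $a\le a_0$ for some $a_0=a_0(N,\alpha)$.

Wherever $w>t^{-\beta}$, we have $|U|\le w$ by~\eqref{core} and~\eqref{Hb}, hence $w_t-\Delta w\le2^{\alpha+2}w^{\alpha+1}$. By the maximum principle, $w$ lies below the solution of $y'=2^{\alpha+2}y^{\alpha+1}$, $y(s)=(a_0+1)s^{-\beta}$. Thus there exists $c=c(N,\alpha)\in(0,1]$ such that $w\le2(a_0+1)s^{-\beta}$ for $s\le t\le(1+c)s$. Together with~\eqref{core} and~\eqref{inner}, this proves~\eqref{S1} with
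\[
A_0:=\max\{2^{1+\beta}(a_0+1),\ C_*(16/c)^\beta+1\}.
\]
This definition is legitimate, because $a_0$, $c$ and $C_*$ depend only on $N$ and $\alpha$.

\emph{Step 3: the choice of $a$.} By continuous dependence, the admissible values form a compact set containing $0$. Let $a$ be its maximum. If $M(a)<m$, then slightly larger values are admissible, by Step~2 and continuous dependence in $L^1\cap L^\infty$. Hence $M(a)=m$.

\emph{Step 4: the limit $s\to0$.} By~\eqref{S1} and parabolic regularity, the functions just obtained converge locally uniformly along a sequence $s\to0$. By~\eqref{S2}, $\|w_a(s)\|_1\le Cs^\gamma$ and $F_a\le Ct^{-1-\beta}e^{-|x|^2/8t}$. The last function is integrable on $(0,T)\times\R^N$, so that~\eqref{S3} follows by dominated convergence. For the last assertion we let $T\to\infty$ as well, and use for $t\ge1$ the integrable bound
\[
F_a\le C(m)\bigl(\|U(t)\|_\infty^\alpha+t^{-\frac{N\alpha}2}\bigr)t^{-\frac N2}e^{-\frac{|x|^2}{8t}}.\qedhere
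\]
\end{proof}

At the final time, a seed is close to a multiple of the heat kernel.

\begin{lem}\label{lProf}
In Proposition~\ref{pSeed}, let $T<\infty$, $0<\kappa\le\frac12$, and suppose $|U|+|w|\le\nu t^{-\beta}$ for $\kappa T\le t\le T$. Then, with $C=C(N,\alpha,\Omega)$,
\[
|w(T,x)-mG_\Omega(T,x,x_0)|\le C\Bigl(\sqrt\kappa+\frac{\nu^\alpha}\kappa\Bigr)^{\frac12}|m|T^{-\frac N2}e^{-\frac{|x-x_0|^2}{16T}}.
\]
\end{lem}

\begin{proof}
The constants in~\eqref{KER} are invariant under dilations, so we may assume $T=1$, and also $m>0$. By~\eqref{S3}, the difference to be estimated is
\[
\int_0^1\!\!\int_\Omega\bigl[G_\Omega(1-t,x,y)-G_\Omega(1,x,x_0)\bigr]F(t,y)\,dy\,dt.
\]
For $t\le\kappa$, the bracket is $O(t+|y-x_0|)$ by~\eqref{KER}, and $F\le Cmt^{-1-N/2}e^{-|y-x_0|^2/8t}$. This part is therefore $O(m\sqrt\kappa)$. For $t\ge\kappa$, we have $F\le C\nu^\alpha\kappa^{-1}w$, $\|w(t)\|_1\le m$, and $e^{(1-t)\DO}w(t)\le w(1)\le A_1m$. This part is therefore $O(m\nu^\alpha/\kappa)$. By~\eqref{S2}, the difference is also $O(me^{-|x-x_0|^2/8})$. We take the geometric mean of the two bounds.
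\end{proof}

\section{Arbitrary initial values in $L^q$}\label{sLq}

Let $\mathcal Q(d)$ be the family of cubes $d(k+[0,1)^N)$, $k\in\Z^N$. We first show that the linear evolution of a function given at time $s$ can be reproduced, at a later time, by point masses placed at time $0$.

\begin{lem}\label{lQuad}
Given $\eta>0$, there exist a power $K\ge4$ of $4$, a power $h\le1$ of $2$, and $\rho,C>0$ with the following property. Let $s>0$, $t=Ks$, $d=h\sqrt s$, and let $g\in L^\infty(\Omega)$ vanish outside a bounded set $Y$. There are finitely many distinct cubes $Q_i\in\mathcal Q(d)$ with centers $x_i$, contained in $\Omega$ and within distance $\rho\sqrt s$ of $Y$, and numbers $m_i\ne0$ such that
\begin{gather}
|m_i|\le Cd^N\|g\|_\infty,\qquad\sum|m_i|\le C\|g\|_1,\label{Q1}\\
\Bigl\|e^{(t-s)\DO}g-\sum m_iG_\Omega(t,\cdot,x_i)\Bigr\|_r\le\eta K^{-\beta}\|g\|_r,\qquad r=1,\infty.\label{Q2}
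\end{gather}
\end{lem}

\begin{proof}
Fix an integer $n>\beta$ and set $P=\sum_{l=0}^{n-1}(I-e^{s\DO})^l$. Then
\[
e^{(t-s)\DO}g-e^{t\DO}Pg=\bigl[(I-e^{s\DO})e^{\frac{t-s}n\DO}\bigr]^ng.
\]
By~\eqref{KER}, this has $L^r$ norm at most $CK^{-n}\|g\|_r$. We fix $K$ so that $CK^{-n}\le\frac\eta3K^{-\beta}$. Let $g_1$ equal $Pg$ within distance $\rho\sqrt s$ of $Y$, and $0$ elsewhere. By the Gaussian upper bound, we can fix $\rho$ so that $\|Pg-g_1\|_r\le\frac\eta3K^{-\beta}\|g\|_r$.

Set $m_i=\int_{Q_i}g_1$ for the cubes $Q_i\in\mathcal Q(d)$ contained in $\Omega$, and discard those with $m_i=0$. Since $\|Pg\|_r\le2^n\|g\|_r$, \eqref{Q1} holds. By~\eqref{KER},
\[
|G_\Omega(t,x,y)-G_\Omega(t,x,x_i)|\le Ch\,t^{-\frac N2}e^{-\frac{c|x-y|^2}{2t}},\qquad y\in Q_i.
\]
If $y$ lies in a cube not contained in $\Omega$, then $G_\Omega(t,x,y)$ itself obeys this bound. Therefore $\|e^{t\DO}g_1-\sum m_iG_\Omega(t,\cdot,x_i)\|_r\le Ch\|g\|_r$, and~\eqref{Q2} follows for $h$ small.
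\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
We may assume $0\in\Omega$. Let $K,h,\rho$ be given by Lemma~\ref{lQuad} with $\eta=2^{-q-2}$. The parameter $\eps>0$ will be chosen small, depending only on $N,\alpha,q,\Omega$. For $j\in\Z$, set
\[
t_j=K^j,\qquad\theta_j=\eps t_j^{-\beta},\qquad d_j=h\sqrt{t_{j-1}},\qquad Z_j=\tfrac12d_j\Z^N,
\]
and let $\Lambda_j$ be the set of centers of the cubes of $\mathcal Q(d_j)$. Since $d_{j+1}/d_j$ is an even integer, the sets $\Lambda_j$ are pairwise disjoint. They do not contain $0$, and $\Lambda_k\subset Z_j$ for $k\ge j$.

\emph{Step 1: the induction.} Fix $J\in\Z$; no constant below depends on $J$ or $u_0$. Let $v_J$ be the bounded solution with initial value $\varphi_J=u_01_{\{|u_0|\le\theta_J/2\}}$. For small $\eps$, it exists on $[0,t_J]$ and $|v_J(t)|\le2e^{t\DO}|\varphi_J|$, by~\eqref{LIN}. We construct regular solutions $v_j$ on $(0,t_j]$, $j\ge J$, such that $z_j=v_j(t_j)$ satisfies
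\begin{equation}\label{IH}
z_j\in L^q(\Omega),\qquad\|z_j\|_\infty\le\theta_j.
\end{equation}
Suppose that $v_j$ is known. Since $t_{j+1}\theta_j^\alpha=K\eps^\alpha$ is small, \eqref{LIN} and Jensen's inequality show that $v_j$ extends to $(0,t_{j+1}]$ and that, for $t_j\le t\le t_{j+1}$,
\begin{equation}\label{EXT}
\begin{gathered}
|v_j(t)|\le2e^{(t-t_j)\DO}|z_j|,\\
|v_j(t)-e^{(t-t_j)\DO}z_j|\le2^{\alpha+1}t_{j+1}e^{(t-t_j)\DO}|z_j|^{\alpha+1}.
\end{gathered}
\end{equation}
Let $C_N$ be such that $\|e^{t\DO}g\|_\infty\le C_N\sup_{Q\in\mathcal Q(d)}d^{-N}\int_Q|g|$ whenever $t\ge d^2$, functions being extended by $0$ outside $\Omega$. Set
\[
\widetilde g_j=\operatorname{sign}(z_j)\bigl(|z_j|-\tfrac12\theta_{j+1}\bigr)^+\in L^1(\Omega).
\]
Let $Y_j$ be the union of the finitely many cubes of $\mathcal Q(\sqrt{t_j})$ on which the mean value of $|\widetilde g_j|$ exceeds $\theta_{j+1}/(8C_N)$, and let $g_j=\widetilde g_j1_{Y_j}$. Lemma~\ref{lQuad}, with $s=t_j$ and $g=-g_j$, provides $n_{j+1}$ points $x_i\in\Lambda_{j+1}$ and masses $m_i$. They satisfy
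\begin{equation}\label{MN}
|m_i|\le C\eps t_{j+1}^\gamma,\qquad n_{j+1}\theta_{j+1}t_{j+1}^{N/2}\le C\|g_j\|_1,
\end{equation}
with $C$ independent of $\eps$. We add to $v_j$ seeds $w_i$ with these centers and masses, one after the other. Each time, we apply Proposition~\ref{pSeed} with $T=t_{j+1}$ to the solution obtained so far. We say that these seeds have \emph{level} $j+1$, and we call the result $v_{j+1}$.

\emph{Step 2: Proposition~\ref{pSeed} applies.} Let $U$ be the sum of $v_j$ and of the seeds of level $j+1$ already added. Put $v_l=v_J$ for $l<J$. If $t_l<t\le t_{l+1}$ with $l\le j$, then
\begin{equation}\label{DEC}
U(t)=v_l(t)+\sum_{\text{level}>l}w_i(t),
\end{equation}
where the seeds have distinct centers, and $|v_l(t)|\le2K^\beta\eps t^{-\beta}$. The centers belong to $Z_{l+1}$, whose mesh is comparable to $\sqrt t$. Hence~\eqref{S2} and~\eqref{MN} give, for every integer $M\ge1$,
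\begin{equation}\label{YOUNG}
|v_l(t)|+\sum_{l<\text{level}\le l+M}|w_i(t)|\le C_M\eps t^{-\beta},
\end{equation}
with $C_M$ independent of $\eps$. The remaining centers belong to $Z_{l+M+1}$, whose mesh is at least $\frac12hK^{(M-1)/2}\sqrt t$. We fix $M$ so large that this mesh exceeds $2R\sqrt t$ and that, for every $x$,
\[
A_1{\sum_y}'e^{-\frac{|x-y|^2}{8t}}\le\frac12,
\]
where the sum is over $y\in Z_{l+M+1}$ with one point nearest to $x$ omitted. We then require $C_M\eps\le\frac12$. Estimating the omitted seed, if there is one, by~\eqref{S1}, we obtain~\eqref{Ha}. We also obtain
\begin{equation}\label{FREE}
|U(t,x)|\le t^{-\beta}\quad\text{if }|x-y|\le R\sqrt t\text{ for some }y\in Z_{l+M+1}\text{ that is not yet a center}.
\end{equation}
Let $y\in\Lambda_{j+1}$ be the next center and $m$ its mass. By~\eqref{MN}, $\tau=R|m|^{1/\gamma}\le C\eps^{1/\gamma}t_{j+1}$. For small $\eps$, we thus have $R\sqrt\tau<d_{j+1}/2$ and $\tau\le t_{j+1-M}$. The first inequality shows that $\{|x-y|\le R\sqrt\tau\}\subset\Omega$. The second shows that $y\in Z_{l+M+1}$ when $t\le\tau$, so that~\eqref{FREE} gives~\eqref{Hb}. Hence the next seed can be added.

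\emph{Step 3: proof of~\eqref{IH} for $j+1$.} By~\eqref{YOUNG}, with any integer $M'$ in place of $M$, Lemma~\ref{lProf} applies to each seed of level $j+1$ with $\kappa=K^{-M'}$ and $\nu=C_{M'}\eps$. We sum the resulting errors by means of~\eqref{Q1}, and use~\eqref{Q2}. Choosing first $M'$ large and then $\eps$ small, we get
\[
z_{j+1}=v_j(t_{j+1})-e^{(t_{j+1}-t_j)\DO}g_j+e_j,\qquad\|e_j\|_r\le2\eta K^{-\beta}\|g_j\|_r,\quad r=1,\infty.
\]
By~\eqref{EXT}, it follows that
\begin{equation}\label{ZJ}
|z_{j+1}|\le e^{(t_{j+1}-t_j)\DO}y_j+|e_j|,\qquad y_j=|z_j|-|g_j|+2^{\alpha+1}t_{j+1}|z_j|^{\alpha+1}.
\end{equation}
Here $|z_j|-|g_j|\le\frac12\theta_{j+1}+|\widetilde g_j-g_j|$, and the last function contributes at most $\frac18\theta_{j+1}$ by the definition of $Y_j$. The nonlinear term is at most $2^{\alpha+1}K^{1+\beta}\eps^\alpha\theta_{j+1}\le\frac18\theta_{j+1}$, and $|e_j|\le2\eta\theta_{j+1}\le\frac14\theta_{j+1}$. So the upper bound for $|z_{j+1}|$ in~\eqref{ZJ} does not exceed $\theta_{j+1}$. This completes the induction.

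\emph{Step 4: the number of seeds.} Let
\[
\Phi_j(r)=r^q-Bt_jr^{q+\alpha},\qquad B=2(q2^{q+\alpha}+1).
\]
Since $q>1$, for small $\eps$ the function $\Phi_{j+1}$ is convex on $[0,2\theta_j]$, with $\frac q2r^{q-1}\le\Phi_{j+1}'(r)\le qr^{q-1}$, and $y_j\le2|z_j|$. We now fix $\eps$, and constants may depend on it. By~\eqref{ZJ} and Jensen's inequality,
\[
\int\Phi_{j+1}(|z_{j+1}|)\le\int\Phi_{j+1}(y_j)+2\eta q\,\theta_{j+1}^{q-1}\|g_j\|_1.
\]
Where $g_j\ne0$ we have $|z_j|-|g_j|=\frac12\theta_{j+1}$. Consequently,
\[
\Phi_{j+1}(y_j)\le\Phi_{j+1}(|z_j|)-q2^{-q}\theta_{j+1}^{q-1}|g_j|+q2^{q+\alpha}t_{j+1}|z_j|^{q+\alpha}.
\]
Finally, $\Phi_{j+1}(r)\le\Phi_j(r)-\frac B2t_{j+1}r^{q+\alpha}$. By the choice of $\eta$ and $B$, these inequalities give
\begin{equation}\label{LYAP}
\int\Phi_{j+1}(|z_{j+1}|)+q2^{-q-1}\theta_{j+1}^{q-1}\|g_j\|_1+t_{j+1}\|z_j\|_{q+\alpha}^{q+\alpha}\le\int\Phi_j(|z_j|).
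\end{equation}
The same computation on $[0,t_J]$, with $g=e=0$, gives $\int\Phi_J(|z_J|)\le\|u_0\|_q^q$. Set
\[
\sigma=\tfrac N2-q\beta>0,\qquad a_j=n_jt_j^\sigma,\qquad b_j=t_j\|z_j\|_{q+\alpha}^{q+\alpha},\qquad c_l=\sum_{k>l}K^{-\sigma(k-l)}a_k,
\]
where $n_j=0$ for $j\le J$ and $b_j=0$ for $j<J$. Summing~\eqref{LYAP} and using~\eqref{MN}, we obtain
\begin{equation}\label{SUM}
\sum_{j\in\Z}(a_j+b_j+c_j)\le C\|u_0\|_q^q,\qquad\|z_j\|_q^q\le\|u_0\|_q^q+Bb_j.
\end{equation}

\emph{Step 5: passage to the limit.} Since $\sigma>0$, \eqref{SUM} shows that $n_j=0$ for large $j$. The construction therefore yields a regular solution $v^J$ on $(0,\infty)$, which satisfies~\eqref{Ha}, \eqref{DEC} and~\eqref{FREE}. By~\eqref{S3}, it solves~\eqref{INT} with initial value $\varphi_J$.

Let $t_l<t\le t_{l+1}$. We have $\|v^J(t)-v_l(t)\|_\infty\le Ct^{-\beta}$, and $\|w_i(t)\|_1\le Ct^\gamma$ by~\eqref{S2}. Interpolation gives
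\begin{equation}\label{CL}
\|v^J(t)-v_l(t)\|_q^q\le Ct^\sigma\sum_{k>l}n_k\le Cc_l.
\end{equation}
Together with~\eqref{EXT} and~\eqref{SUM}, this implies, for $l\ge J$,
\begin{equation}\label{LQ}
\|v^J(t)\|_q\le\bigl(\|u_0\|_q^q+Cb_l\bigr)^{1/q}+Cc_l^{1/q}.
\end{equation}
Moreover, the integral of $|v^J-v_l|^{q+\alpha}$ over $(t_l,t_{l+1})\times\Omega$ is at most $Cc_l$, by~\eqref{CL}. That of $|v_l|^{q+\alpha}$ is at most $Cb_l$ if $l\ge J$, and $\int_0^{t_J}\|v_J\|_{q+\alpha}^{q+\alpha}\le C\|u_0\|_q^q$. Hence $f(v^J)$ is bounded in $L^r((0,\infty)\times\Omega)$, where $r=\frac{q+\alpha}{1+\alpha}>1$.

Along a sequence $J\to-\infty$, $v^J$ converges locally uniformly to a regular solution $u$, and $b_l,c_l$ converge for each $l$. By Fatou's lemma the limit sequences are summable, and $u$ satisfies~\eqref{LQ} with these sequences for all $l$. Therefore
\begin{equation}\label{LS}
\|u(t)\|_q\le C\|u_0\|_q,\qquad\limsup_{t\downarrow0}\|u(t)\|_q\le\|u_0\|_q.
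\end{equation}
Since $f(v^J)\rightharpoonup f(u)$ in $L^r((0,\infty)\times\Omega)$ and $\varphi_J\to u_0$ in $L^q(\Omega)$, $u$ solves~\eqref{INT}. In particular $\|u(t)-e^{t\DO}u_0\|_r\le C\|f(u)\|_rt^{1-1/r}$, so that $u(t)\rightharpoonup u_0$ in $L^q(\Omega)$ as $t\downarrow0$. By~\eqref{LS} and uniform convexity, the convergence is strong. Continuity into $L^q(\Omega)\cap C_0(\Omega)$ for $t>0$ follows from Duhamel's formula, because $u$ is locally bounded in $L^q\cap L^\infty$.

\emph{Step 6: nonuniqueness.} The solution $u$ satisfies~\eqref{Ha}. Since $0$ is never a center, \eqref{FREE} shows that it satisfies~\eqref{Hb} with $x_0=0$ and any $\tau$. By~\eqref{LIN} on $[t/2,t]$ and~\eqref{LS}, $\|u(t)\|_\infty\le Ct^{-N/2q}\|u_0\|_q$, so that $\int_1^\infty\|u\|_\infty^\alpha<\infty$. For small $m\ne0$, Proposition~\ref{pSeed} with $T=\infty$ thus provides a seed $w^m$ with center $0$ and mass $m$. Set $u^0=u$ and $u^m=u+w^m$. By~\eqref{S2}, $\|w^m(t)\|_q^q\le Ct^\sigma$ and $w^m\in L^{q+\alpha}((0,\infty)\times\Omega)$. By~\eqref{S3}, the $u^m$ solve~\eqref{INT} and are distinct.
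\end{proof}

\section{Arbitrary initial values in $L^1$}\label{sL1}

In this section $\alpha\ge\frac2N$. The next lemma moves the initial value of a bounded solution in a given direction, with almost no effect at later times.

\begin{lem}\label{lStep}
There exists $\vartheta=\vartheta(N,\alpha)\in(0,1)$ with the following property. Let $v$ be a bounded solution on $[0,T]$, let $\eps>0$, and let $g$ be a multiple of the characteristic function of a closed cube $Q\subset\Omega$. Then there is a bounded solution $u$ on $[0,T]$ such that
\begin{gather*}
\|u(0)-v(0)-g\|_1\le\vartheta\|g\|_1,\qquad\int_0^T\|f(u)-f(v)\|_1\le3\|g\|_1,\\
\|u(t)-v(t)\|_\infty\le\eps\quad\text{for }\eps\le t\le T.
\end{gather*}
\end{lem}

\begin{proof}
By symmetry we may assume $g=-c1_Q$ with $c>0$. Let $U$ be the bounded solution with initial value $v(0)+g$. Choose $T_0\in(0,T]$ and $B$ so that $|U|,|v|\le B$ on $[0,T_0]$. Divide $Q$ into cubes of side $d$ with centers $x_i$; we shall let $d\to0$. Set
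\[
m=cd^N,\qquad\tau=d^{2+\frac2{N\alpha}},\qquad\text{so that}\qquad m^\alpha\tau^{-\frac{N\alpha}2}=c^\alpha d^{-1}.
\]
Let $0<\nu\le2^{-\alpha-1}$ be a constant, depending only on $N$ and $\alpha$, to be fixed in Step~2. Define $s>0$ by
\[
m^\alpha\int_0^\tau(t+s)^{-\frac{N\alpha}2}dt=\nu.
\]
This is possible because the integral diverges for $s=0$, which is where $\alpha\ge\frac2N$ is used. For $s=\tau$ the left-hand side is at most $c^\alpha\tau/d$, so that $s<\tau$ when $d$ is small.

\emph{Step 1: a bump that gains mass.} For $0\le a\le m$, let $W_a$ be the solution on $\R^N$ with initial value $aG(s)$. By~\eqref{LIN}, $aG(t+s)\le W_a(t)\le2aG(t+s)$ on $[0,\tau]$. Since $\int W_a(\tau)=a+\int_0^\tau\!\int W_a^{\alpha+1}$, we obtain
\[
a\bigl(1+c_0\nu(a/m)^\alpha\bigr)\le\int W_a(\tau)\le2a,\qquad c_0=(4\pi)^{-\frac{N\alpha}2}(\alpha+1)^{-\frac N2}.
\]
Hence there exists $a\in[m/2,m]$ such that $W=W_a$ satisfies $\int W(\tau)=m$. Moreover, $a\le\vartheta m$ with $\vartheta=(1+2^{-\alpha}c_0\nu)^{-1}$. Fix $\chi\in C^\infty_{\mathrm c}(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$, and set
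\[
Z(t,x)=\sum_i\chi\Bigl(\frac{x-x_i}d\Bigr)W(t,x-x_i),\qquad0\le t\le\tau.
\]
We let $u$ be the solution with initial value $v(0)+g+Z(0)$. The first estimate of the lemma holds because $\|Z(0)\|_1\le\vartheta\|g\|_1$.

\emph{Step 2: uniform bounds.} The function $\overline Z(t,x)=2m\sum_iG(t+s,x-x_i)$ dominates $Z$ and $2e^{t\DO}Z(0)$. Since $\overline Z\le C(N)(m(t+s)^{-N/2}+c)$,
\[
(\alpha+1)(B+\overline Z)^\alpha\le C_1\omega(t)+C_2,\qquad\omega(t)=m^\alpha(t+s)^{-\frac{N\alpha}2}1_{\{t<d^2\}},
\]
where $C_1=C_1(N,\alpha)$ and $C_2$ is independent of $d$. Note that $\int_0^\tau\omega=\nu$ and $\int_\tau^\infty\omega\le c^\alpha d$. We fix $\nu$ so that $C_1\nu\le\frac18$, and reduce $T_0$ so that $C_2T_0\le\frac14$. Then $\int_0^{T_0}(C_1\omega+C_2)\le\frac12$ for small $d$. By~\eqref{LIN} and continuation, $u$ exists on $[0,T_0]$ and $0\le u-U\le\overline Z$. Furthermore, $w=u-v$ satisfies
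\begin{equation}\label{W1}
\|w(t)\|_1\le4\|g\|_1\quad(0\le t\le T_0),\qquad\int_0^{T_0}\|f(u)-f(v)\|_1\le2\|g\|_1.
\end{equation}

\emph{Step 3: the interval $[0,\tau]$.} The function $U+Z$ solves the equation up to the error
\[
[Z_t-\Delta Z-f(Z)]+[f(U)+f(Z)-f(U+Z)],
\]
which is supported in $Q$. We claim that it tends to $0$ in $L^1((0,\tau)\times\Omega)$. We have $t+s\le2\tau$, and $d^2/\tau$ is a negative power of $d$. Hence $W$ and the derivatives of $W(0)$ are $O(d^k)$ on $\{|x|\ge d/8\}$, for every $k$. By local parabolic estimates, so is $\nabla W$ on $\{|x|\ge d/4\}$. The first bracket therefore tends to $0$ uniformly. The second is bounded by $C(1+Z^\alpha)$. Since $\int_0^\tau\!\int Z^{\alpha+1}\le\|g\|_1$ and $\tau\to0$, the claim follows from H\"older's inequality.

By Step~2 and Gronwall's lemma, $\|u(\tau)-U(\tau)-Z(\tau)\|_1\to0$. Since $U(\tau)-v(\tau)\to g$ in $L^1(\Omega)$, we get $w(\tau)=g+Z(\tau)+o(1)$ in $L^1(\Omega)$. On each small cube, $g$ has integral $-m$ and $Z(\tau)\ge0$ has integral $m(1+o(1))$. By~\eqref{KER}, it follows that
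\begin{equation}\label{W2}
\|e^{(t-\tau)\DO}w(\tau)\|_1\to0\quad\text{as }d\to0,\text{ for every }t>0.
\end{equation}

\emph{Step 4: conclusion.} Let $\ell(t)=\limsup_{d\to0}\|w(t)\|_1$ for $0<t\le T_0$. We write Duhamel's formula for $w$ from time $\tau$, and use~\eqref{W1}, \eqref{W2}, $\int_\tau^\infty\omega\to0$ and Fatou's lemma. This gives $\ell(t)\le C_2\int_0^t\ell$, so that $\ell=0$. Let $t_1=\min\{\eps,T_0\}$. By~\eqref{LIN} on $[t_1/2,t_1]$, $w(t_1)\to0$ in $L^1\cap L^\infty$. By continuous dependence, $u$ exists on $[0,T]$ for small $d$, and $w(t)\to0$ in $L^1\cap L^\infty$ uniformly on $[t_1,T]$. Together with~\eqref{W1}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
Fix $\delta\in(0,1)$ such that $\vartheta'=\delta+\vartheta(1+\delta)<1$. We define bounded solutions $v_n$ on $[0,T]$, starting from $v_1=v$. Given $v_n$, let $r_n=u_0-v_n(0)\in L^1(\Omega)$. Choose a linear combination $g$ of characteristic functions of disjoint closed cubes in $\Omega$ such that $\|r_n-g\|_1\le\delta\|r_n\|_1$. Applying Lemma~\ref{lStep} successively to the terms of $g$, we obtain $v_{n+1}$ such that
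\begin{gather*}
\|r_{n+1}\|_1\le\vartheta'\|r_n\|_1,\qquad\int_0^T\|f(v_{n+1})-f(v_n)\|_1\le6\|r_n\|_1,\\
\|v_{n+1}(t)-v_n(t)\|_\infty\le2^{-n}\eps\quad\text{for }2^{-n}\eps\le t\le T.
\end{gather*}
Thus $r_n\to0$ in $L^1(\Omega)$, and $f(v_n)-f(v)$ converges in $L^1((0,T)\times\Omega)$. By~\eqref{INT}, $v_n-v$ converges in $C([0,T],L^1(\Omega))$. Moreover, $v_n$ converges uniformly on $[t,T]\times\Omega$ for every $t>0$. The limit $u$ has the required properties.

For the last assertions, take for $v(0)$ the bounded part of $u_0$, or take $v=0$ if $u_0\in L^1(\Omega)$. Let $\phi\in C^\infty_{\mathrm c}(\Omega)$, $\phi\ge0$, $\phi\not\equiv0$. For small $\lambda$, the bounded solutions with initial values $v(0)+\lambda\phi$ exist on $[0,T]$ and take distinct values at time $T$. Each of these values is a uniform limit of values $u(T)$ of solutions with initial value $u_0$. So there are infinitely many such solutions.
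\end{proof}

\section{Bounded perturbations of self-similar solutions}\label{sSS}

Let $0<\alpha<\frac4{N-2}$ and $\mu\in\R$. By~\cite[Proposition~3.1 and~(4.2)]{CDNW2}, there are infinitely many sign-changing classical solutions $U(t,x)=t^{-\beta}\varphi(x/\sqrt t)$ on $(0,\infty)\times\R^N$ such that $U(t)\to\mu|x|^{-2/\alpha}$ as $t\downarrow0$, uniformly away from $0$, and
\begin{equation}\label{USS}
|U|^\alpha+|\nabla U|^{\frac{2\alpha}{\alpha+2}}\le\frac C{t+|x|^2}.
\end{equation}
We fix one of them and set $V=f'(U)$. We also fix $\max\{1,\frac N2\}<r<\infty$. Given $\sigma>0$ and $0<T\le1$, let $X$ be the space of functions $F$ on $(0,T)\times\R^N$ with finite norm $\|F\|_X=\operatorname{ess\,sup}_tt^{1-\sigma}\|F(t)\|_r$. Set
\[
\mathcal D_0F(t)=\int_0^te^{(t-s)\Delta}F(s)\,ds,\qquad\mathcal DF(t)=\int_0^te^{(t-s)\DO}F(s)_{|\Omega}\,ds,
\]
the latter being extended by $0$ outside $\Omega$. The next lemma uses the Lyapunov--Perron method. The compactness property on which it rests is also used in~\cite{GHLL}.

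\begin{lem}\label{lInv}
For all but countably many $\sigma>0$, the operator $I-V\mathcal D_0$ has a linear right inverse $\mathcal R$ on $X$, bounded independently of $T$.
\end{lem}

\begin{proof}
For $\xi\in L^r(\R^N)$, let $\mathcal T\xi=2^{N/r}z(4,2\,\cdot)$, where $z_t-\Delta z=Vz$ and $z(1)=\xi$. By~\eqref{USS}, $V(t)e^{(t-1)\Delta}$ is compact on $L^r(\R^N)$ for $t>1$. By Duhamel's formula, $\mathcal T$ is thus a compact perturbation of an operator of norm at most $1$, and its spectrum outside the closed unit disc is countable. Suppose that the circle of radius $4^\sigma$ does not meet the spectrum. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for its interior and exterior.

Given $H\in X$, extended by $0$ for $t>T$, we look for a solution of $z_t-\Delta z=Vz+H$ on $(0,\infty)$. Since $4V(4t,2x)=V(t,x)$, the equation for $\xi_j=2^{jN/r}z(4^j,2^j\cdot)$ reads $\xi_{j+1}=\mathcal T\xi_j+\eta_j$. Here $\eta_j$ is linear in $H$ and $\|\eta_j\|_r\le C4^{j\sigma}\|H\|_X$. A solution is
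\[
\xi_j=\sum_{k<j}\mathcal T^{j-1-k}\Pi_-\eta_k-\sum_{k\ge j}\mathcal T^{j-1-k}\Pi_+\eta_k,
\]
and $\|\xi_j\|_r\le C4^{j\sigma}\|H\|_X$. The corresponding $z$ satisfies $\|z(t)\|_r\le Ct^\sigma\|H\|_X$. Hence $z=\mathcal D_0(Vz+H)$, and we set $\mathcal RH=Vz+H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thD}]
Let $x_0=0$. We choose $\sigma$ as in Lemma~\ref{lInv} such that $\kappa=\frac N{2r}-\sigma$ lies in $(0,\frac1{\alpha+1})$. Then
\begin{equation}\label{DF}
\|\mathcal DF(t)\|_r\le Ct^\sigma\|F\|_X,\qquad\|\mathcal DF(t)\|_\infty\le Ct^{-\kappa}\|F\|_X,
\end{equation}
and likewise for $\mathcal D_0$. Let $\Psi\in C^\infty_{\mathrm c}(\Omega)$ equal $1$ on a ball $B_{2\delta}$. Let $v$ be the bounded solution with initial value $u_0-\mu\Psi|x|^{-2/\alpha}$. The function $u=\Psi U+v+\mathcal DF$ is a regular solution if $F=\mathcal N(F)$, where
\[
\mathcal N(F)=f(\Psi U+v+\mathcal DF)-f(v)-\Psi f(U)+2\nabla\Psi\cdot\nabla U+U\Delta\Psi
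\]
in $\Omega$, and $\mathcal N(F)=0$ outside. We have $|\mathcal N(0)|\le C(1+|U|^\alpha)1_{\operatorname{supp}\Psi}$, so that $\|\mathcal N(0)\|_X\le CT^\kappa$ by~\eqref{USS}.

We claim that the Lipschitz constant of $\mathcal N-V\mathcal D_0$ on the unit ball of $X$ tends to $0$ with $T$. Since $\kappa<\beta$, \eqref{DF} shows that $t^\beta|u-U|\to0$ as $t\to0$, uniformly on $\Omega$ and for $F$ in this ball. As $t^\beta U$ is bounded, $t|f'(u)-V|\to0$ uniformly. This takes care of $\mathcal N-V\mathcal D$, and it remains to consider $V(\mathcal D-\mathcal D_0)$. On $\{|x|\ge\delta\}$, $V$ is bounded, and the contribution to the norm is $O(T)$. In $B_{2\delta}$, $(\mathcal D-\mathcal D_0)F$ solves the heat equation with initial value $0$. By~\eqref{DF} and interior regularity, it is $O(t^k)\|F\|_X$ on $B_\delta$ for every $k$. The claim follows.

For small $T$, the map $F\mapsto\mathcal R(\mathcal N(F)-V\mathcal D_0F)$ is therefore a strict contraction of the unit ball. Its fixed point satisfies $F=\mathcal N(F)$, and the corresponding $u$ satisfies $|u-U|\le Ct^{-\kappa}$. Thus $t^\beta u(t,\sqrt t\,x)\to\varphi(x)$ as $t\downarrow0$. So $u$ changes sign, and different profiles give different solutions.

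Let $\eps>0$. On $\{|x|\ge\eps\}$ we have $|F|\le C_\eps t^{-\kappa(\alpha+1)}$, which is integrable at $t=0$. Using the Gaussian bound for the remaining part of $F$, we see that $\mathcal DF(t)\to0$ uniformly on $\{|x|\ge2\eps\}$. Since $v(t)\to v(0)$ in $L^p_\Loc(\overline\Omega)$ for $p<\infty$, the initial condition holds as stated. The assertion on $C_0(\Omega)$ follows from the same property of $v$, from~\eqref{DF}, and from parabolic regularity.

Finally, let $\alpha>\frac2N$. By~\eqref{USS}, $\Psi U(t)$ converges in $L^1(\Omega)$ as $t\downarrow0$, and $|\Psi U|^{\alpha+1}\in L^1((0,T)\times\Omega)$. Since $|f(u)|\le C(|\Psi U|^{\alpha+1}+t^{-\kappa(\alpha+1)})$, we obtain~\eqref{INT} by letting the initial time tend to $0$ in Duhamel's formula.
\end{proof}

\appendix

\section{Linear estimates}

We use freely the local existence, comparison, continuous dependence and regularity theory for bounded solutions, see~\cite{QS}. Suppose $w$ is a bounded solution of $w_t-\Delta w=Vw$ on $[s,t]\times\Omega$ with the Dirichlet condition, where $V$ is bounded. The maximum principle gives
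\begin{equation}\label{LIN}
|w(t)|\le\exp\Bigl(\int_s^t\|V\|_\infty\Bigr)e^{(t-s)\DO}|w(s)|.
\end{equation}
This applies to the difference of two solutions $u,v$ of~\eqref{NLH}, with $0\le V\le(\alpha+1)\max\{|u|,|v|\}^\alpha$.

The heat kernel satisfies $0\le G_\Omega(t,x,y)\le G(t,x-y)$ and, for all $t>0$,
\begin{equation}\label{KER}
t|\partial_tG_\Omega(t,x,y)|+\sqrt t\,|\nabla_yG_\Omega(t,x,y)|\le Ct^{-\frac N2}e^{-\frac{c|x-y|^2}t}.
\end{equation}
For bounded $\Omega$ and $t\le1$, see~\cite[Chapter~IV, \S16]{LSU}. The case $t\ge1$ follows from the exponential decay of the semigroup. Since $G_\Omega$ vanishes for $y\in\partial\Omega$, its extension by $0$ is Lipschitz in $y\in\R^N$, with the same bound.

\section{A universal bound}

Let $0<\alpha<\frac4{N-2}$. Quittner's theorem~\cite[Theorem~1]{Q} states that $u_t-\Delta u=u^{\alpha+1}$ has no positive classical solution on $\R\times\R^N$. The rescaling argument of Pol\'a\v cik, Quittner and Souplet~\cite{PQS} turns it into the following estimate.

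\begin{lem}\label{lUB}
There exists $C_*=C_*(N,\alpha)$ such that, if $u$ is a classical solution of $u_t-\Delta u=f(u)$ in $\{|t-t_0|<r^2,\ |x-x_0|<r\}$ and $u\ge-r^{-2\beta}$ there, then $u(t_0,x_0)\le C_*r^{-2\beta}$.
\end{lem}

\begin{proof}
We may assume $r=1$ and $(t_0,x_0)=(0,0)$. Suppose that $u_n\ge-1$ are solutions with $u_n(0,0)\to\infty$. Let $d(t,x)=\frac12-|t|^{1/2}-|x|$, and let $(t_n,x_n)$ maximize $d^{2\beta}|u_n|$ on $\{d\ge0\}$. Set $M_n=|u_n(t_n,x_n)|$ and $R_n=\frac12d(t_n,x_n)M_n^{\alpha/2}$. Both tend to infinity. The solutions
\[
M_n^{-1}u_n(t_n+M_n^{-\alpha}t,\ x_n+M_n^{-\alpha/2}x)
\]
take values in $[-M_n^{-1},4^\beta]$ on $\{|t|^{1/2}+|x|\le R_n\}$, and equal $1$ at the origin for large $n$. A subsequence converges to a bounded, nonnegative, nontrivial solution on $\R\times\R^N$. It is positive, by the strong maximum principle and the uniqueness of bounded solutions. This contradicts Quittner's theorem.
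\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} J. M. Ball, Remarks on blow-up and nonexistence theorems for nonlinear evolution equations, Quart. J. Math. Oxford 28 (1977), 473--486.

\bibitem{BS} S. Blatt and M. Struwe, Well-posedness of the supercritical Lane--Emden heat flow in Morrey spaces, ESAIM Control Optim. Calc. Var. 22 (2016), 1370--1381.

\bibitem{BC} H. Brezis and T. Cazenave, A nonlinear heat equation with singular initial data, J. Anal. Math. 68 (1996), 277--304.

\bibitem{CDNW1} T. Cazenave, F. Dickstein, I. Naumkin and F. B. Weissler, Sign-changing self-similar solutions of the nonlinear heat equation with positive initial value, arXiv:1706.01403.

\bibitem{CDNW2} T. Cazenave, F. Dickstein, I. Naumkin and F. B. Weissler, Perturbations of self-similar solutions, arXiv:1805.04466.

\bibitem{CZ} C. Celik and Z. Zhou, No local $L^1$ solution for a nonlinear heat equation, Comm. Partial Differential Equations 28 (2003), 1807--1831.

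\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, Ann. of Math. 170 (2009), 1417--1436.

\bibitem{GHLL} I. Glogi\'c, M. Hofmanov\'a, T. Lange and E. Luongo, Non-uniqueness of mild solutions to supercritical heat equations, arXiv:2501.17032.

\bibitem{HW} A. Haraux and F. B. Weissler, Non-uniqueness for a semilinear initial value problem, Indiana Univ. Math. J. 31 (1982), 167--189.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., Providence, 1968.

\bibitem{LRSV} R. Laister, J. C. Robinson, M. Sier\.z\c ega and A. Vidal-L\'opez, A complete characterisation of local existence for semilinear heat equations in Lebesgue spaces, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1519--1538.

\bibitem{MT} J. Matos and E. Terraneo, Nonuniqueness for a critical nonlinear heat equation with any initial data, Nonlinear Anal. 55 (2003), 927--936.

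\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations, Indiana Univ. Math. J. 56 (2007), 879--908.

\bibitem{Q} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. 170 (2021), 1113--1136.

\bibitem{QS} P. Quittner and Ph. Souplet, \emph{Superlinear parabolic problems}, 2nd ed., Birkh\"auser, Cham, 2019.

\bibitem{T1} B. T. Torebek, Nonuniqueness and failure of positivity preservation for doubly critical semilinear heat equations, arXiv:2610.40315.

\bibitem{T2} B. T. Torebek, Instantaneous complete blow-up for the doubly critical semilinear heat equation, arXiv:2611.36014.

\bibitem{W} F. B. Weissler, Local existence and nonexistence for semilinear parabolic equations in $L^p$, Indiana Univ. Math. J. 29 (1980), 79--102.

\end{thebibliography}

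\end{document}
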